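\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{times}

\theoremstyle{plain}
\newtheorem{X}{X}
\newtheorem*{theorem}{Theorem}
\newtheorem{lemma}[X]{Lemma}
\newtheorem{proposition}[X]{Proposition}
\newtheorem{corollary}[X]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[X]{Remark}

\renewcommand{\thesubsection}{\arabic{subsection}}
\def\1{{1\mkern-7mu1}}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\Ker{\operatorname{Ker}}
\newcommand\Coker{\operatorname{Coker}}
\newcommand\Tor{\operatorname{Tor}}
\newcommand\Spec{\operatorname{Spec}}
\newcommand\TR{\mathrm{TR}}
\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\Dbc{\mathsf{D}_{c}^{b}(R)}
\newcommand\pp{\mathfrak{p}}

\begin{document}

\title{The de Rham-Witt and $\Z_{p}$-cohomologies of a singular or open variety}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
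Let $X$ be a complete scheme over a perfect field of characteristic $p$,
possibly singular and nonreduced, and let $W\Omega_X^\bullet$ be its de
Rham-Witt complex (Illusie 1979). We show that $R\Gamma(W\Omega_X^\bullet)$ is
a coherent complex over the Raynaud ring $R$, and that
\[
H^{i}(X,\Z_{p}(r))\cong\Hom_{\Dbc}(\1,R\Gamma(W\Omega_{X}^{\bullet})(r)[i]).
\]
For smooth $X$, these are theorems of Illusie and Raynaud (1983) and of Milne
and Ramachandran (2005). For an arbitrary separated scheme of finite type we
obtain the same formula with compact supports, using a canonical pro-object of
$\Dbc$. Resolution of singularities is not assumed.
\end{abstract}

\subsection{Introduction}

One expects an absolute cohomology group to be a group of morphisms out of the
identity object of a triangulated category (Deligne 1994, 3.1). For $p$-adic
cohomology over a perfect field $k$ of characteristic $p$, a suitable category
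is $\Dbc$, the category of coherent complexes over the Raynaud ring. Let
$\nu_n(r)\subset W_n\Omega_X^r$ be the \'etale subsheaf generated by the forms
$d\log[u_1]\cdots d\log[u_r]$, and put
$H^i(X,\Z_p(r))=\varprojlim_n H^{i-r}(X_{\mathrm{et}},\nu_n(r))$ (Milne 1986,
\S1). Milne and Ramachandran (2005) proved that
\begin{equation}
H^{i}(X,\Z_{p}(r))\cong\Hom_{\Dbc}(\1,R\Gamma(W\Omega_{X}^{\bullet})(r)[i])
\label{main}
\end{equation}
when $X$ is smooth and complete.

The sheaves $W\Omega_X^\bullet$ and $\nu_n(r)$ are defined on every
$k$-scheme. The proof of (\ref{main}) uses smoothness in two places. One is the
exact sequence presenting $\nu_\bullet(r)$ as the kernel of $1-F$, which
Morrow (2019) has since extended to all schemes of characteristic $p$. The
other is the finiteness theorem of Illusie and Raynaud (1983, II 2.2), which
says that $R\Gamma(W\Omega_X^\bullet)$ is coherent. This rests on the formula
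$R_1\otimes^L_RW\Omega_X^\bullet\cong\Omega_X^\bullet$, where
$R_1=R/(VR+dVR)$, and the formula fails for singular $X$. For example, if
$X=\Spec k[t]/(t^2)$ and $p$ is odd, then $[t]$ is killed by $F$ and by $Fd$,
and so it defines a nonzero class in $\Tor_2$.

We prove that the $\Tor$ sheaves are nevertheless coherent
$\mathcal{O}_X$-modules. We deduce that \emph{the finiteness theorem and the
isomorphism {\rm(\ref{main})} hold for every complete scheme over $k$}, with no
change in the definitions. We then remove completeness. To every separated
scheme $X$ of finite type over $k$ we attach a pro-object
$R\Gamma_c(W\Omega_X^\bullet)$ of $\Dbc$, independent of the compactification
used to define it, such that
\[
H^{i}_c(X,\Z_{p}(r))\cong\Hom_{\text{pro-}\Dbc}
(\1,R\Gamma_c(W\Omega_{X}^{\bullet})(r)[i]).
\]
Already for the affine line, no single coherent complex has this property
(Remark \ref{line}).

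Milne and Ramachandran (2015, \S6) attach several objects of $\Dbc$ to a
variety that need not be smooth or complete, but there the right hand side of
(\ref{main}) serves as the definition of the left. Ekedahl (1986) described
$\Dbc$ by means of $F$-gauges, and Zhang (2026) has interpreted this
description on the syntomification of $k$. For singular schemes, the closest
earlier work is that of Berthelot, Bloch, and Esnault (2007). They treat the
sheaf $W\mathcal{O}_X\otimes\Q$, for which they prove finiteness and
independence of the compactification. Our results are integral and concern the
whole complex. Bhatt, Lurie, and Mathew (2021) introduced a different complex
for singular schemes, the saturated de Rham-Witt complex; see Illusie 2021 for
the finiteness problems that it raises. That complex is torsion-free and does
not see nilpotents. We keep the original complex, which is the one containing
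the sheaves $\nu_n(r)$, and most of our work goes into controlling its torsion.

In \S3 we bound the exponent of the torsion, using alterations and a descent
theorem of Land and Tamme. In \S4, which is the main step, we pass from this
bound to coherence by commutative algebra. Compact supports are treated in \S5,
and the theorem is proved in \S6.

Throughout, $W=W(k)$, and a \emph{scheme} is a separated scheme of finite type
over $k$. It is \emph{complete} if it is proper over $k$.

\subsection{The Raynaud ring}

The ring $R=R^0\oplus R^1$ is generated over $W$ by a $\sigma$-linear $F$ and a
$\sigma^{-1}$-linear $V$ of degree $0$ and a linear $d$ of degree $1$, with
$FV=VF=p$, $d^2=0$, and $FdV=d$. It follows that $dF=pFd$ and $Vd=pdV$. All
$R$-modules are graded. For a complex $M$ of $R$-modules, $M^{j\bullet}$
denotes its part of module degree $j$. The Tate twist $M(r)$ is $M$ shifted by
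$r$ in the module degree and by $-r$ in the complex degree, so that
$M(r)^{0\bullet}=M^{r\bullet}[-r]$. The object $\1$ is $W$, placed in degree
$0$, with $F=\sigma$.

Let $R_n=R/(V^nR+dV^nR)$. For a module $M$, the complex $R_n\otimes_R^LM$ is
represented by the complex $C_n(M)$ whose part of degree $j$ is
\begin{equation}
M^{j-1}\xrightarrow{\,x\mapsto(-F^ndx,\,F^nx)\,}M^j\oplus M^{j-1}
\xrightarrow{\,(a,b)\mapsto V^na+dV^nb\,}M^j
\label{cn}
\end{equation}
(Illusie and Raynaud 1983, I 3.2). The transition map $C_{n+1}(M)\to C_n(M)$ is
$p$, $V\oplus V$, and $1$ on the three terms. We write
$\tau_i(M)=\Tor_i^R(R_1,M)$. The \emph{completion} of a bounded complex $M$ is
$\hat M=R\varprojlim R_n\otimes_R^LM$, and $M$ is \emph{complete} if
$M\to\hat M$ is an isomorphism.

A module is \emph{coherent} if it has a finite filtration whose quotients are
degree shifts of modules of the following two types. Those of type I are
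concentrated in degree $0$ and finitely generated over $W$, with $V$
topologically nilpotent. Those of type II are the modules
\[
U_l=\Bigl(k_\sigma[[V]]\xrightarrow{\,d\,}\textstyle\prod_{n\ge l}k\,dV^n\Bigr),
\qquad l\in\Z.
\]
Here $d\ne0$, $F$ is zero on $U_l^0$, $V$ is zero on $U_l^1$, and $F$ acts on
$U_l^1$ by the shift $dV^n\mapsto dV^{n-1}$, $dV^l\mapsto0$. The objects of
$\Dbc$ are the bounded complexes with coherent cohomology. We use the following
results of Ekedahl, Illusie, and Raynaud (Illusie 1983, 2.4, 2.5.3; they are
also recalled in Milne and Ramachandran 2015, \S1).

\begin{itemize}
\item[(E1)] The map $R_n\otimes_R^LM\to R_n\otimes_R^L\hat M$ is an isomorphism
for every $n$. In particular, $\hat M$ is complete.
\item[(E2)] A bounded complex $M$ is coherent if and only if it is complete and
the total cohomology of $R_1\otimes_R^LM$ is finite-dimensional over $k$. The
category $\Dbc$ is triangulated, and the coherent modules form an abelian
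subcategory of the category of modules.
\item[(E3)] If $M$ is a coherent module, then $(\bigcup_sF^sdM)/dM$ has finite
length over $W$.
\end{itemize}

We shall also use derived completeness of an abelian group with respect to an
endomorphism $t$, which will be $p$ or $V$ (Stacks Project, Tag 091N). An
inverse limit of groups on which $t$ is nilpotent is derived $t$-complete, and
the property passes to kernels and cokernels of maps commuting with $t$. If $N$
is derived $t$-complete, then $\Hom_{\Z[t]}(\Z[t,t^{-1}],N)=0$. Hence, for a
subgroup $D$ of $N$,
\begin{equation}
D\subset tD\implies D=0.
\label{nak}
\end{equation}
A derived $p$-complete torsion group is killed by a power of $p$ (Bhatt 2019).

The next lemma is a variant of the computation in Ekedahl 1985, p90, and Milne
and Ramachandran 2005.

\begin{lemma}
\label{hom}
Let $M$ be a bounded complex of $R$-modules whose cohomology is derived
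$p$-complete in each degree, for example, a coherent complex. Then
$R\Hom(\1,M(r))[r]$ is canonically the fibre of
$1-F\colon M^{r\bullet}\to M^{r\bullet}$.
\end{lemma}

\begin{proof}
Consider right multiplication by $1-F$ on $R$. On the domain $R^0$ it is
injective, and its cokernel is $\1$, because $F^n\equiv1$ and
$V^n\equiv V^nF^n=p^n$ modulo $R^0(1-F)$. On the free $W$-module $R^1$ it is
congruent to the identity modulo $p$, because $dF=pFd$. It is therefore
injective on $R^1$, and $p$ is invertible on its cokernel $Q$. We obtain exact
sequences
\[
0\to R\xrightarrow{\cdot(1-F)}R\to R/R(1-F)\to0,\qquad
0\to Q\to R/R(1-F)\to\1\to0 .
\]
As $M\cong R\varprojlim M\otimes^L\Z/p^n$, we have $R\Hom(Q,M(r))=0$. Finally,
$R\Hom(R,M(r))=M^{r\bullet}[-r]$.
\end{proof}

\subsection{Torsion}

We recall some properties of the de Rham-Witt complex of a scheme $X$ (Illusie
1979, I 1, I 2; Langer and Zink 2004, Appendix). The ringed space
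$W_nX=(X,W_n\mathcal{O}_X)$ is a scheme of finite type over $W_n(k)$, and $W_n$
preserves proper maps. The sheaf $W_n\Omega^j_X$ is coherent on $W_nX$ and is
compatible with \'etale localization. The limit $W\Omega_X^\bullet$ is a sheaf
of differential graded algebras and of $R$-modules, in which $F$ is
multiplicative and $xVy=V(Fx\cdot y)$. The absolute Frobenius acts on
$W\Omega^j_X$ as $p^jF$. On an affine scheme, $W\Omega^j$ has no higher
cohomology. If $P$ is a smooth $k$-algebra, then $W\Omega^\bullet_P$ is
torsion-free and $R_n\otimes_R^LW\Omega_P^\bullet\cong W_n\Omega_P^\bullet$
(Illusie and Raynaud 1983, II 1.2).

Let $A$ be a finitely generated $k$-algebra. Choose a simplicial resolution
$P_\bullet\to A$ by polynomial $k$-algebras, each in finitely many variables.
Put $P=P_0$ and
\[
L_A=\Coker(\partial_0-\partial_1\colon W\Omega^\bullet_{P_1}\to
W\Omega^\bullet_{P}).
\]
The universal property of $W_\bullet\Omega^\bullet$ shows that it preserves
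reflexive coequalizers, and so
\begin{equation}
R_n\otimes_RL_A\cong W_n\Omega_A^\bullet .
\label{level}
\end{equation}
In \S4 we shall see that the resulting map $L_A\to W\Omega_A^\bullet$ is an
isomorphism. Here we bound the torsion of $L_A$.

We use $p$-typical topological restriction homology $\TR$, which is a
localizing invariant, and the following three results.

\begin{itemize}
\item For a smooth $k$-algebra $B$, there is an isomorphism
$\TR_b(B)\cong W\Omega^b_B$, natural in the ring $B$ and compatible with $V$
(Hesselholt 1996, Theorem B).
\item Let $B\to B'$ be a map of connective ring spectra that is bijective on
$\pi_0$, and suppose that the homotopy groups of $B$ and $B'$ are killed by
$p$. Then $\TR(B)[1/p]\to\TR(B')[1/p]$ is an equivalence. This is a case of
Antieau et al.\ 2022, Theorem C, because the homotopy groups for the cyclotomic
$t$-structure are those of $\TR$ (Antieau and Nikolaus 2021).
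\item Let $E$ be a localizing invariant that is \emph{truncating}, i.e.,
$E(B)\simeq E(\pi_0B)$ for all connective ring spectra $B$. Then $E$ is
invariant under nilpotent thickenings and takes abstract blow-up squares to
cartesian squares (Land and Tamme 2019, Theorems B and E).
\end{itemize}

\noindent The idea of combining the last result with transfers appears in
Mathew 2021, \S2, for $K(1)$-local invariants.

For a closed subscheme $Z$ of a scheme $X$, let $\TR(X,Z)$ be the fibre of
$\TR(X)\to\TR(Z)$. Let $\psi$ be the composite of $V$ with pull-back by the
absolute Frobenius. It is a natural endomorphism of $\TR(X,Z)$, and for $B$
smooth it acts on $\TR_b(B)$ as $Vp^bF=p^{b+1}$. Fix $j\ge0$, and define
\[
h^i(X,Z)=\TR_{j-i}(X,Z)\otimes_{\Z[\psi]}\Q[\psi]_{(\psi-p^{j+1})},\qquad
h^i(X)=h^i(X,\emptyset).
\]
Localization is exact, and so there is a long exact sequence for a pair, and a
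\v{C}ech spectral sequence for a finite open covering.

\begin{lemma}
\label{h}
Let $f\colon X'\to X$ be a morphism, and let $Z'=Z\times_XX'$.
\begin{enumerate}
\item[(a)] We have $h^i(X)\cong h^i(X_{\mathrm{red}})$. If $f$ is proper and is
an isomorphism over $X\smallsetminus Z$, then $h^i(X,Z)\cong h^i(X',Z')$.
\item[(b)] If $f$ is finite, flat, and surjective, then $h^i(X,Z)\to
h^i(X',Z')$ is injective.
\item[(c)] If $X$ is smooth, then $h^i(X)\cong H^i(X,W\Omega^j_X)\otimes\Q$.
\item[(d)] If $X=\Spec A$, then $h^i(X)=0$ for $i>0$, and $h^0(X)$ is the
quotient $L_A^j\otimes\Q$ of $h^0(\Spec P)=W\Omega^j_P\otimes\Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By the second result above, the localizing invariant
$\mathcal{C}\mapsto\TR(\mathcal{C}\otimes_{\mathbb S}\mathbb{F}_p)[1/p]$ is
truncating, and it agrees with $\TR[1/p]$ on $k$-algebras, hence on schemes.
Now apply the third result.

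(b) The functor $f_*$ preserves perfect complexes and commutes with base change
to $Z$, so it defines a map $\TR(X',Z')\to\TR(X,Z)$. The composite $f_*f^*$ is
multiplication by the class of $f_*\mathcal{O}_{X'}$ in $K_0(X)$. The
difference between this class and its rank vanishes on the members of a finite
open covering, and so is nilpotent. Hence the class is a unit in
$K_0(X)\otimes\Q$, and $f^*$ is injective on $\TR_*(X,Z)\otimes\Q$. It remains
injective after localization.

(c) For affine $X$, the localization kills $\TR_b(X)$ unless $b=j$. The general
case follows from the \v{C}ech spectral sequence.

(d) We have $\TR=\varprojlim\TR^n$, and each $\TR^n$ is a finite extension of
homotopy orbit spectra of topological Hochschild homology. Thus the $\TR^n$ are
connective and commute with geometric realizations. A countable limit of
connective spectra also commutes with geometric realizations, and so
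$\TR(A)\simeq|\TR(P_\bullet)|$. This gives a first quadrant spectral sequence
\[
E^2_{ab}=\pi_a(W\Omega^b_{P_\bullet})\implies\TR_{a+b}(A),
\]
compatible with $\psi$. After localization, only the row $b=j$ remains.
\end{proof}

\begin{proposition}
\label{torsion}
For every scheme $X$, we have $h^i(X)=0$ for $i<0$. For every finitely
generated $k$-algebra $A$, the torsion of $L_A$ is killed by a power of $p$.
\end{proposition}

\begin{proof}
We prove by induction on $\dim X$ that $h^i(X)=0$ for $i<0$, and that there is
a morphism $X'\to X$, with $X'$ smooth over $k$, for which $h^0(X)\to h^0(X')$
is injective. By Lemma \ref{h}(a), we may suppose that $X$ is reduced. If it
has dimension $0$, it is then smooth.

Let $Y\to X$ be the disjoint union of smooth alterations of the irreducible
components of $X$ (de Jong 1996, 4.1). By flattening (Raynaud and Gruson 1971,
I 5.2.2), there exist a nowhere dense closed subscheme $Z$ of $X$, proper maps
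$X_1\to X$ and $Y_1\to Y$ that are isomorphisms over $X\smallsetminus Z$, and a
finite flat surjective $X$-morphism $Y_1\to X_1$. Let $E$ be the inverse image
of $Z$ in $Y$. Lemma \ref{h}(a,b) shows that $h^i(X,Z)\to h^i(Y,E)$ is
injective.

Both $Z$ and $E$ have dimension less than $\dim X$. For $i\le0$ we therefore
have $h^{i-1}(E)=0$, and so $h^i(Y,E)\to h^i(Y)$ is injective. Hence
$h^i(X,Z)\to h^i(Y)$ is injective for $i\leq0$. From the exact sequence
$h^i(X,Z)\to h^i(X)\to h^i(Z)$, we see that
\[
h^i(X)\to h^i(Y)\oplus h^i(Z)
\]
is injective for $i\le0$. With Lemma \ref{h}(c), this completes the induction.

Now take $X=\Spec A$. On replacing $X'$ with the disjoint union of the members
of an affine covering, we may suppose that $X'=\Spec A'$. By Lemma \ref{h}(d),
the map $L^j_A\to W\Omega^j_{A'}$ has torsion kernel. Its target is
torsion-free, so its kernel is exactly the torsion of $L_A^j$. This kernel is
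derived $p$-complete, and hence is killed by a power of $p$. Finally,
$L_A^j=0$ for $j>\dim P$.
\end{proof}

\subsection{Coherence}

Let $M$ be a quotient of two graded ideals of $W\Omega_P^\bullet$ that are
stable under $F$, $V$, and $d$. Let $\lambda\in W(P)$ act on the outer terms of
(\ref{cn}) by multiplication, and on the middle term by
\begin{equation}
\lambda\cdot(a,b)=(F^n\lambda\cdot a-F^nd\lambda\cdot b,\ F^n\lambda\cdot b).
\label{action}
\end{equation}
The Leibniz rule and the formula $xVy=V(Fx\cdot y)$ show that this makes
$(C_n(M))_n$ a projective system of complexes of $W(P)$-modules.

The ideal $VW(P)$ kills each $\tau_i(M)$. For $i=0,2$, this follows from
$V\lambda\cdot x=V(\lambda Fx)$. For $i=1$, note that $Va+dVb=0$ implies
$pa+db=0$, so that
\[
V\lambda\cdot(a,b)=(-d(\lambda b),\,p\lambda b),
\]
which is the boundary of $V(\lambda b)$. Thus the $\tau_i(M)$ are $P$-modules,
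and their long exact sequences are $P$-linear. The same formulas make
$\tau_i(W\Omega_A^\bullet)$ an $A$-module.

The first lemma is of Artin--Rees type. Its proof is modelled on Gabber's proof
that the images of a Cartier operator stabilize (Gabber 2004, 13.1; see also
Blickle and B\"ockle 2011).

\begin{lemma}
\label{ar}
Let $N$ be a $P$-module with an additive endomorphism $V$ such that
$gV(x)=V(g^px)$ for $g\in P$. Assume that $N$ is derived $V$-complete and that
$N/VN$ is finitely generated. If $S$ is a finitely generated submodule of $N$
containing $\Ker V$, then $S\cap V^eN=0$ for some $e$.
\end{lemma}

\begin{proof}
The $V^nN$ are submodules, and the $N/V^nN$ are finitely generated because $P$
is finite over $P^p$. Suppose that all the modules $S_n=S\cap V^nN$ are
nonzero. Their supports decrease, and so are eventually equal to a fixed
nonempty closed set. Let $\pp$ be a generic point of this set. For large $n$,
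the module $(S_n)_\pp$ is nonzero and of finite length. Choose $e$ so that it
is independent of $n$ for $n\geq e$.

Extend $V$ to $N_\pp$ by $V(x/g^p)=V(x)/g$. Its kernel lies in $S_\pp$, and
$V^n(N_\pp)=(V^nN)_\pp$. Put $D=\bigcap_nV^nN_\pp$. By the choice of $e$, we
have $S_\pp\cap V^eN_\pp\subset D$. We claim that
\begin{equation}
y\in V^eN_\pp\ \text{ and }\ Vy\in D\implies y\in D.
\label{div}
\end{equation}
Indeed, for each $n\ge e$ we can write $Vy=Vy_n$ with $y_n\in V^nN_\pp$. Then
$y-y_n\in S_\pp\cap V^eN_\pp\subset D$, and so $y\in V^nN_\pp$.

Let $K$ be the inverse image of $D$ in $N$. It is a submodule containing $S_e$.
Its image in $N/V^{e+1}N$ is finitely generated and vanishes at $\pp$, so
$gK\subset V^{e+1}N$ for some $g\notin\pp$. By (\ref{div}), $gK\subset VK$.
Therefore
\[
g^2K\subset gVK=V(g^pK)\subset V(g^2K).
\]
Now (\ref{nak}) gives $g^2K=0$, which contradicts $(S_e)_\pp\ne0$.
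\end{proof}

Let $M$ be the quotient of $W\Omega_P^\bullet$ by a graded ideal stable under
$F$, $V$, and $d$. Each $R_n\otimes_RM$ is a quotient of $W_n\Omega_P^\bullet$,
and so is a noetherian $W(P)$-module. We call $M$ \emph{admissible} if it is
derived $V$-complete and $\tau_1(M)$ is finitely generated over $P$.

\begin{lemma}
\label{adm}
The module $L_A$ is admissible.
\end{lemma}

\begin{proof}
It is the cokernel of a map of derived $V$-complete groups. Write
$L_A=W\Omega_P^\bullet/I$, so that $\tau_1(L_A)$ is a submodule of $\tau_0(I)$.
As $\partial_0$ and $\partial_1$ have a common section,
$I=\partial_0(\Ker\partial_1)$, and $\Ker\partial_1$ is a direct summand of the
$R$-module $W\Omega^\bullet_{P_1}$. Thus $I$ is an ideal, and $\partial_0$
induces a surjection
\[
\Ker(\partial_1\colon\Omega^\bullet_{P_1}\to\Omega_P^\bullet)
=\tau_0(\Ker\partial_1)\longrightarrow\tau_0(I),
\]
linear with respect to $\partial_0\colon P_1\to P$. Its source is finitely
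generated over $P_1$, and so $\tau_0(I)$ is finitely generated over $P$.
\end{proof}

\begin{lemma}
\label{rel}
If $M$ is admissible, then there is an integer $c\geq1$ such that, for all
$m\ge c$,
\[
V^ma+dV^mb=0\implies V^ca\in pM\text{ and }V^cb\in pM .
\]
\end{lemma}

\begin{proof}
Let $N=M/FM$, and let $\lambda\in W(P)$ act on it as multiplication by
$F\lambda$. Since $FV=p$ and $pM\subset FM$, this makes $N$ a $P$-module. It is
derived $V$-complete and satisfies $gV(x)=V(g^px)$. Since $dV=FdV^2$, the group
$N/VN$ is a quotient of $\tau_0(M)$. The action of $P$ has been twisted by the
Frobenius map, which is finite, and so $N/VN$ is finitely generated.

By (\ref{action}), the map $\tau_1(M)\to N$, $(a,b)\mapsto b$, is $P$-linear.
Its image $S$ is therefore finitely generated. If $Vb=Fy$, then
$dVb=pFdy=VF^2dy$, and so $(-F^2dy,b)$ is a cycle. Thus $S$ contains the kernel
of $V$ on $N$. By Lemma \ref{ar}, $S\cap V^eN=0$ for some $e$. In particular,
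$V$ is injective on $V^eN$.

Put $c=e+1$, and suppose that $V^ma+dV^mb=0$ with $m\ge c$. The class of
$V^{m-1}b$ in $N$ lies in $S\cap V^eN$, and so is zero. The class of
$V^ma=-FdV^{m+1}b$ is also zero. It follows that $V^ea$ and $V^eb$ lie in $FM$.
Now apply $V$.
\end{proof}

\begin{lemma}
\label{fin}
Let $M$ be an admissible module whose torsion is killed by a power of $p$. Then
$\tau_2(M)$ is finitely generated over $P$, and the projective systems
$(\Tor_i^R(R_n,M))_n$ are pro-zero for $i=1,2$.
\end{lemma}

\begin{proof}
Multiplication by $p$ presents $pM$ as a quotient of $M$, and hence of
$W\Omega^\bullet_P$. Both $pM$ and $\bar M=M/pM$ are derived $V$-complete.
Consider the exact sequence
\[
\tau_2(\bar M)\to\tau_1(pM)\to\tau_1(M)\to\tau_1(\bar M)\to\tau_0(pM).
\]
It shows that $\bar M$ is admissible. Let $c$ be the integer given by Lemma
\ref{rel} for $\bar M$. We have
\[
\tau_2(\bar M)=\{x\in\bar M\mid Fx=0,\ Fdx=0\}.
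\]
If such an $x$ has the form $V^{c+1}a+dV^{c+1}b$, then $dV^cb=Fx=0$ and
$dV^ca=Fdx=0$. Lemma \ref{rel} gives $V^cb=V^ca=0$, and so $x=0$. Thus
$\tau_2(\bar M)$ embeds in the noetherian module $R_{c+1}\otimes_R\bar M$, and
is finitely generated. The exact sequence now shows that $pM$ is admissible.

By induction, $p^sM$ is admissible and $\tau_2(p^sM/p^{s+1}M)$ is finitely
generated for every $s$. Let $p^e$ kill the torsion of $M$. Then $p^eM$ is
torsion-free, so $\tau_2(p^eM)=0$. Hence $\tau_2(M)$ is finitely generated.

The elements of $\Tor_2^R(R_n,M)$ are torsion elements of $M$, and the
transition maps are multiplication by $p$. This system is therefore pro-zero.

Let $c$ now be the integer given by Lemma \ref{rel} for $M$. The transition map
sends a $1$-cycle $(a,b)$ of $C_{n+c}(M)$ to $(V^ca,V^cb)$, which is a
$1$-cycle of $C_n(pM)$. We can repeat this with $pM$, $p^2M,\ldots$. Thus, for
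each $n$, there is an $m$ such that the image of $\Tor_1^R(R_m,M)$ in
$\Tor_1^R(R_n,M)$ is contained in the image of $\Tor_1^R(R_n,p^{e+n}M)$. The
inclusion $p^{e+n}M\subset p^eM$ is isomorphic to the endomorphism $p^n$ of
$p^eM$. It induces zero on $\Tor_1^R(R_n,-)$ because $p^nR_n=0$.
\end{proof}

\begin{proposition}
\label{local}
Let $A$ be a finitely generated $k$-algebra.
\begin{enumerate}
\item[(a)] The map $L_A\to W\Omega_A^\bullet$ is an isomorphism. The $R$-module
$W\Omega_A^\bullet$ is complete, and its torsion is killed by a power of $p$.
\item[(b)] The $A$-modules $\tau_i(W\Omega_A^\bullet)$ are finitely generated.
\item[(c)] For $g\in A$, the map
$\tau_i(W\Omega_A^\bullet)[1/g]\to\tau_i(W\Omega^\bullet_{A[1/g]})$ is an
isomorphism.
\end{enumerate}
\end{proposition}

\begin{proof}
By Proposition \ref{torsion} and Lemma \ref{adm}, Lemma \ref{fin} applies to
$L_A$. With (\ref{level}), it shows that the completion of $L_A$ is
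$W\Omega_A^\bullet$. By (E1), $W\Omega_A^\bullet$ is complete and
$\tau_i(L_A)\cong\tau_i(W\Omega_A^\bullet)$. This proves (b).

Every element of $\varprojlim R_n\otimes_RL_A$ is the image of a convergent
series $\sum(V^na_n+dV^nb_n)$ in $W\Omega_P^\bullet$, and so
$L_A\to W\Omega_A^\bullet$ is surjective. Its kernel $D$ has $\tau_0(D)=0$,
that is, $D^j=VD^j+dVD^{j-1}$ for all $j$. Induction on $j$ and (\ref{nak})
show that $D=0$. This proves (a).

For (c), let $M=W\Omega_A^\bullet$ and $M'=M[1/[g]]$. Extend $F$ to $M'$ as a
ring homomorphism, $d$ as a derivation, and $V$ by
$V([g]^{-pm}x)=[g]^{-m}Vx$. This makes $M'$ an $R$-module, and (\ref{action})
shows that $C_n(M')=C_n(M)[1/[g]]$. Hence $R_n\otimes_RM'\cong
W_n\Omega^\bullet_{A[1/g]}$, and the systems $(\Tor^R_i(R_n,M'))_n$ are
pro-zero for $i>0$. The completion of $M'$ is therefore
$W\Omega^\bullet_{A[1/g]}$, and (c) follows from (E1).
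\end{proof}

For a closed subscheme $Z$ of $X$, let $W_n\Omega^\bullet_{X,Z}$,
$W\Omega^\bullet_{X,Z}$, and $\nu_n(r)_{X,Z}$ denote the kernels of restriction
from $X$ to $Z$. The first two restriction maps are surjective on the sections
over any open affine, because both groups of sections are quotients of those of
a polynomial ring. The third is a surjection of \'etale sheaves, because units
lift locally.

\begin{proposition}
\label{global}
Let $Z$ be a closed subscheme of a complete scheme $X$.
\begin{enumerate}
\item[(a)] The complex $R\Gamma(W\Omega^\bullet_{X,Z})$ lies in $\Dbc$.
\item[(b)] There are isomorphisms $H^i(X,W\Omega^j_{X,Z})\otimes\Q\cong
h^i(X,Z)$, natural in the pair $(X,Z)$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) As $\Dbc$ is triangulated, we may suppose that $Z$ is empty. The complex
$R\Gamma(W\Omega_X^\bullet)$ is represented by the alternating \v{C}ech complex
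of a finite affine covering. This is a bounded complex of complete modules, and
so it is complete. By Proposition \ref{local}(b,c), there are coherent
$\mathcal{O}_X$-modules $\mathcal{T}_0,\mathcal{T}_1,\mathcal{T}_2$ such that
$\mathcal{T}_b(\Spec A)=\tau_b(W\Omega_A^\bullet)$ for every open affine
$\Spec A$. On applying $C_1$ to the \v{C}ech complex, we get a spectral
sequence
\[
E_2^{a,-b}=H^a(X,\mathcal{T}_b)\implies
H^{a-b}(R_1\otimes^L_RR\Gamma(W\Omega_X^\bullet)).
\]
Its terms are finite-dimensional, and almost all are zero. Now apply (E2).

(b) By Lemma \ref{h}(d) and Propositions \ref{torsion} and \ref{local}(a),
$h^*(\Spec A)$ is $W\Omega^j_A\otimes\Q$, concentrated in degree $0$. This
identification is natural in $A$, because a homomorphism of $k$-algebras lifts
to the polynomial rings presenting them. Hence, for $U$ open and affine in $X$,
$h^*(U,U\cap Z)$ is $W\Omega^j_{X,Z}(U)\otimes\Q$, concentrated in degree $0$.
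Now apply the \v{C}ech spectral sequence.
\end{proof}

In the situation of the proposition, the $W$-modules
$H^i(X,W_n\Omega^j_{X,Z})$ have finite length, and
$R\Gamma(W\Omega^j_{X,Z})\cong R\varprojlim R\Gamma(W_n\Omega^j_{X,Z})$.
Therefore
\begin{equation}
H^i(X,W\Omega^j_{X,Z})\cong\varprojlim\nolimits_nH^i(X,W_n\Omega^j_{X,Z}).
\label{lim}
\end{equation}
We give this module the limit topology. It is linearly compact, and $F$, $V$,
$d$, and the pull-back maps are continuous. Recall that a continuous semilinear
map of linearly compact $W$-modules has closed image, and that $\varprojlim$ is
exact on projective systems of such modules.

\subsection{Compact supports}

A \emph{compactification} of a scheme $X$ is a complete scheme $\bar X$
containing $X$ as a schematically dense open subscheme. Compactifications exist
by Nagata's theorem. Between two of them there is at most one morphism
extending the identity of $X$, and any two are dominated by a third. Let $J$ be
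a coherent ideal on $\bar X$ with zero set $\bar X\smallsetminus X$, and let
$Z_N$ be the subscheme defined by $J^N$. Define
\begin{align*}
R\Gamma_c(W\Omega_X^\bullet)&=\bigl(R\Gamma(W\Omega^\bullet_{\bar
X,Z_N})\bigr)_{N\ge1},\\
H^i_c(X,\Z_p(r))&=\varprojlim\nolimits_{N,n}H^{i-r}(\bar
X_{\mathrm{et}},\nu_n(r)_{\bar X,Z_N}).
\end{align*}
By Proposition \ref{global}, the first is a pro-object of $\Dbc$. Neither
depends on $J$, and for complete $X$ they reduce to
$R\Gamma(W\Omega_X^\bullet)$ and $H^i(X,\Z_p(r))$. The definitions follow that
of Deligne (1966) for coherent sheaves. For the complement of a divisor with
normal crossings in a smooth variety, similar groups occur in the duality
theorem of Jannsen, Saito, and Zhao (2018).

\begin{lemma}
\label{dcc}
Let $M_1\supset M_2\supset\cdots$ be coherent modules killed by a power of $p$.
If $\bigcap M_N=0$, then $M_N=0$ for large $N$.
\end{lemma}

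\begin{proof}
For a coherent torsion module $M$, the number of quotients of type II in a
filtration is the length of $M[V^{-1}]$ over $W_\sigma((V))$. It is therefore
additive in exact sequences. After omitting finitely many terms, we may suppose
that it is the same for all the $M_N$. Then $M_1/M_N$ has only quotients of
type I, and so it has finite length and $V$ is nilpotent on it. As $d=F^ndV^n$
for all $n$, it follows that $d$ is zero on $M_1/M_N$. Thus
$dM_1\subset\bigcap M_N=0$. Consequently $M_1$ has no quotient of type II in
its filtration, and so it has finite length.
\end{proof}

\begin{proposition}
\label{indep}
Up to a canonical isomorphism, the pro-object $R\Gamma_c(W\Omega_X^\bullet)$ is
independent of $\bar X$. Its transition maps become isomorphisms when tensored
with $\Q$.
\end{proposition}

\begin{proof}
The second assertion follows from Proposition \ref{global}(b) and Lemma
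\ref{h}(a). For the first, let $f\colon\bar X'\to\bar X$ be a morphism of
compactifications. Then $f^{-1}(X)=X$. Put $Z'_N=Z_N\times_{\bar X}\bar X'$,
and consider the maps of coherent modules
\[
u_N\colon H^i(R\Gamma(W\Omega^\bullet_{\bar X,Z_N}))\to
H^i(R\Gamma(W\Omega^\bullet_{\bar X',Z'_N})).
\]
By the same two results, their kernels and cokernels are torsion. Being
coherent, each is killed by a power of $p$.

We next show that $\varprojlim u_N$ is an isomorphism. Fix $n$, and put
$\mathfrak a=W_n(J)$. The subsheaves $W_n\Omega^j_{\bar X,Z_N}$ ($N\geq1$) and
$\mathfrak a^mW_n\Omega^j_{\bar X}$ ($m\geq1$) are cofinal in each other. In
one direction, $W_n\Omega^j_{Z_N}$ is killed by a power of $\mathfrak a$. In
the other, the universal property shows that $W_n\Omega^\bullet_{\bar X,Z_N}$
is the differential graded ideal generated by $W_n(J^N)$. The formula
$V^s[g^{(m+1)p^s}x]=[g]^{m+1}V^s[x]$, applied to local generators $g$ of $J$,
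shows that $W_n(J^N)\subset\mathfrak a^{m+1}$ for large $N$, and
$d(\mathfrak a^{m+1})\subset\mathfrak a^mW_n\Omega^1_{\bar X}$. The same
holds on $\bar X'$.

Deligne (1966, Propositions 4 and 5) shows that, for a coherent sheaf
$\mathcal F$ on a noetherian scheme, the pro-object $(\mathfrak a^m\mathcal
F)_m$ depends only on the restriction of $\mathcal F$ to the complement of the
zero set of $\mathfrak a$. He also shows that its formation commutes with
$Rf_*$ when $f$ is proper and is an isomorphism over that complement. On
applying this to $W_n\bar X'\to W_n\bar X$, we find that
\[
\varprojlim\nolimits_NH^i(\bar X,W_n\Omega^j_{\bar X,Z_N})\cong
\varprojlim\nolimits_NH^i(\bar X',W_n\Omega^j_{\bar X',Z'_N}).
\]
Take the limit over $n$ and interchange the limits. By (\ref{lim}),
$\varprojlim u_N$ is an isomorphism.

Let $(K_N)$ be either $(\Ker u_N)$ or $(\Coker u_N)$. By linear compactness,
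$\varprojlim K_N=0$, and for each $N$ the images of the $K_{N'}$ in $K_N$ have
zero intersection. Lemma \ref{dcc} shows that $(K_N)$ is pro-zero.

Use Godement resolutions to form the projective system of the cones of the maps
$R\Gamma(W\Omega^\bullet_{\bar X,Z_N})\to R\Gamma(W\Omega^\bullet_{\bar
X',Z'_N})$. Its cohomology is pro-zero and lies in a fixed finite range of
degrees. A sufficiently long composite of maps between such complexes, each
zero on cohomology, is zero. Thus the system of cones is pro-zero in $\Dbc$,
and $f^*$ is an isomorphism of pro-objects.
\end{proof}

\subsection{Theorem and corollaries}

\begin{theorem}
Let $X$ be a separated scheme of finite type over a perfect field $k$ of
characteristic $p\ne0$, let $i\in\Z$, and let $r\ge0$.
\begin{enumerate}
\item[(a)] If $X$ is complete, then $R\Gamma(W\Omega_X^\bullet)$ lies in
$\Dbc$, and there is a canonical isomorphism
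\[
H^{i}(X,\Z_{p}(r))\cong\Hom_{\Dbc}(\1,R\Gamma(W\Omega_{X}^{\bullet})(r)[i]).
\]
\item[(b)] In general, $R\Gamma_c(W\Omega_X^\bullet)$ and $H^i_c(X,\Z_p(r))$
depend only on $X$, and there is a canonical isomorphism
\[
H^{i}_c(X,\Z_{p}(r))\cong\Hom_{\text{\rm pro-}\Dbc}
(\1,R\Gamma_c(W\Omega_{X}^{\bullet})(r)[i]).
\]
\end{enumerate}
\end{theorem}

\begin{proof}
By Propositions \ref{global} and \ref{indep}, it suffices to construct, for a
complete scheme $X$ and a closed subscheme $Z$, an isomorphism
\begin{equation}
\Hom_{\Dbc}(\1,R\Gamma(W\Omega^\bullet_{X,Z})(r)[i])\cong
\varprojlim\nolimits_nH^{i-r}(X_{\mathrm{et}},\nu_n(r)_{X,Z})
\label{pair}
\end{equation}
natural in $(X,Z)$. Indeed, (a) is then the case $Z=\emptyset$, and (b) follows
on passing to the limit over the pairs $(\bar X,Z_N)$.

On every scheme of characteristic $p$, the sequence of \'etale prosheaves
\[
0\to\nu_\bullet(r)\to W_\bullet\Omega^r\xrightarrow{1-F}W_\bullet\Omega^r\to0
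\]
is exact (Morrow 2019, Corollary 4.1; for $r=0$ it is the Artin-Schreier-Witt
sequence). The sequence for $X$ maps onto that for $Z$, and so the sequence of
kernels is exact. The \'etale and Zariski cohomology groups of
$W_n\Omega^r_{X,Z}$ agree. Lemma \ref{hom} therefore gives
\[
R\Hom(\1,R\Gamma(W\Omega^\bullet_{X,Z})(r))[r]\cong
R\varprojlim\nolimits_nR\Gamma(X_{\mathrm{et}},\nu_n(r)_{X,Z}).
\]
To deduce (\ref{pair}), we must show that
$\varprojlim^1_nH^a(X_{\mathrm{et}},\nu_n(r)_{X,Z})=0$ for all $a$.

Put $M=H^a(X,W\Omega^r_{X,Z})$ and $M_n=H^a(X,W_n\Omega^r_{X,Z})$. The system
$(M_n)$ satisfies the Mittag-Leffler condition, and so it is pro-isomorphic to
the system of the images of $M$ in the $M_n$. The pro-group
$(H^a(X_{\mathrm{et}},\nu_n(r)_{X,Z}))_n$ is an extension of the kernel of
$1-F$ on $(M_n)$ by the corresponding cokernel in degree $a-1$. The cokernel is
a quotient of a Mittag-Leffler system, and so its $\varprojlim^1$ is zero. The
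$\varprojlim^1$ of the kernel is the quotient of the closure of $(1-F)M$ by
$(1-F)M$. It remains to prove that $(1-F)M$ is closed in $M$. For this we use
coherence.

Let $M'=H^a(X,W\Omega^{r-1}_{X,Z})$ and $B=\bigcup_sF^sdM'$. The submodule
$dM'$ is closed in $M$, and it has finite colength in $B$ by (E3). Hence $B$ is
closed in $M$, and $dM'$ is open in $B$. For $z\in M'$,
\[
dz=(1-F)\Bigl(-d\sum\nolimits_{n\ge1}V^nz\Bigr).
\]
Thus $(1-F)B$ is an open subgroup of $B$, and so it is closed in $M$.

For each $n$, the submodule $B+V^nM$ is closed and stable under $F$. It has
finite colength, because $R_n\otimes_R-$ takes coherent modules to modules of
finite length. It is therefore open. A $\sigma$-linear endomorphism of a
$W$-module of finite length has only finitely many fixed points, and so $1-F$
has finite fibres on $M/(B+V^nM)$.

Now suppose that $(1-F)x_m\to y$. For each $n$, the classes of the $x_m$ modulo
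$B+V^nM$ lie in a finite set. After passing to a diagonal subsequence, we may
suppose that
\[
x_{m+1}-x_m=b_m+V^mv_m,\qquad b_m\in B,\quad v_m\in M .
\]
Put $x=x_1+\sum_mV^mv_m$. Then $y-(1-F)x$ is the limit of the elements
$(1-F)(b_1+\cdots+b_m)$, and so it lies in $(1-F)B$. Hence $y\in(1-F)M$.
\end{proof}

The general theory of coherent complexes now applies to singular schemes.

\begin{corollary}
Let $X$ be a complete scheme. The torsion of $H^i(X,W\Omega_X^j)$ is killed by
a power of $p$, and the quotient by the torsion is finitely generated over $W$.
The hypercohomology groups $\mathbb H^n(X,W\Omega_X^\bullet)$ are finitely
generated over $W$, and the slope spectral sequence
\[
E_1^{j,i}=H^i(X,W\Omega_X^j)\implies\mathbb H^{i+j}(X,W\Omega_X^\bullet)
\]
degenerates at $E_1$ modulo torsion.
\end{corollary}

\begin{proof}
The corresponding statements hold for every object of $\Dbc$ (Illusie 1983,
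2.4, 2.5.4; Milne and Ramachandran 2015, \S1).
\end{proof}

\begin{corollary}
\label{fg}
Let $X$ be a complete scheme. If $k$ is finite, then $H^i(X,\Z_p(r))$ is a
finitely generated $\Z_p$-module. If $k$ is algebraically closed, then the
torsion of $H^i(X,\Z_p(r))$ is killed by a power of $p$, and the quotient by
the torsion is finitely generated over $\Z_p$.
\end{corollary}

\begin{proof}
We prove the same statements for $\Hom(\1,M(r)[i])$, where $M$ is any object of
$\Dbc$. Both properties pass to subquotients and extensions. By Lemma
\ref{hom}, it therefore suffices to check them for the kernel and cokernel of
$1-F$ on the components of the modules of types I and II. On $U_l^0$, the map
$1-F$ is the identity. On $U_l^1$, it is surjective with kernel isomorphic to
$k$. A module of type I is finitely generated over $\Z_p$ when $k$ is finite.
When $k$ is algebraically closed, $1-F$ is surjective on it, with kernel
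finitely generated over $\Z_p$.
\end{proof}

\begin{remark}
\label{line}
In part (b) of the theorem, the pro-object cannot be replaced by an object of
$\Dbc$. Let $k$ be finite, let $X=\mathbb A^1$ and $\bar X=\mathbb P^1$, and
let $t$ be a parameter at infinity. As $H^0(\mathbb P^1,W_n\Omega^1)=0$, the
group $G=\varprojlim_{N,n}H^0(Z_N,\nu_n(1))$ embeds in $H^2_c(\mathbb
A^1,\Z_p(1))$. The image of $G$ in $\varprojlim_N\Omega^1_{Z_N}=k[[t]]\,dt$
contains $du/u$ for every $u\in k[[t]]^\times$, and so it is an infinite group
killed by $p$. Thus $H^2_c(\mathbb A^1,\Z_p(1))$ is not finitely generated over
$\Z_p$. By the proof of Corollary \ref{fg}, it is not of the form
$\Hom(\1,M(1)[2])$ with $M$ in $\Dbc$.
\end{remark}

\begin{remark}
A different theory is obtained by sheafifying the $W_n\Omega^j$ and $\nu_n(r)$
for a topology in which abstract blow-ups are coverings. We do not prove that
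the complexes of that theory are coherent, and we do not know how to do so
without resolution of singularities.
\end{remark}

\subsection{References}

\small\setlength{\parindent}{0in}\setlength{\parskip}{3pt}

Antieau, Benjamin; Mathew, Akhil; Morrow, Matthew; Nikolaus, Thomas: On the
Beilinson fiber square. Duke Math. J. 171, 3707--3806 (2022).

Antieau, Benjamin; Nikolaus, Thomas: Cartier modules and cyclotomic spectra.
J. Amer. Math. Soc. 34, 1--78 (2021).

Berthelot, Pierre; Bloch, Spencer; Esnault, H\'el\`ene: On Witt vector
cohomology for singular varieties. Compos. Math. 143, 363--392 (2007).

Bhatt, Bhargav: Torsion completions are bounded. J. Pure Appl. Algebra 223,
1940--1945 (2019).

Bhatt, Bhargav; Lurie, Jacob; Mathew, Akhil: Revisiting the de Rham-Witt
complex. Ast\'erisque 424 (2021).

Blickle, Manuel; B\"ockle, Gebhard: Cartier modules: finiteness results. J.
Reine Angew. Math. 661, 85--123 (2011).

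Deligne, Pierre: Cohomologie \`a support propre et construction du foncteur
$f^!$. Appendix to R. Hartshorne, Residues and duality. Lecture Notes in Math.
20, Springer, Berlin, 1966.

Deligne, Pierre: A quoi servent les motifs? Motives (Seattle, WA, 1991),
143--161, Proc. Sympos. Pure Math. 55, Part 1, Amer. Math. Soc., 1994.

Ekedahl, Torsten: On the multiplicative properties of the de Rham-Witt complex.
II. Ark. Mat. 23, 53--102 (1985).

Ekedahl, Torsten: Diagonal complexes and $F$-gauge structures. Travaux en
Cours. Hermann, Paris, 1986.

Gabber, Ofer: Notes on some $t$-structures. Geometric aspects of Dwork theory,
711--734, de Gruyter, Berlin, 2004.

Hesselholt, Lars: On the $p$-typical curves in Quillen's $K$-theory. Acta Math.
177, 1--53 (1996).

Illusie, Luc: Complexe de de Rham-Witt et cohomologie cristalline. Ann. Sci.
\'Ec. Norm. Sup. 12, 501--661 (1979).

Illusie, Luc: Finiteness, duality, and K\"unneth theorems in the cohomology of
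the de Rham-Witt complex. Algebraic geometry (Tokyo/Kyoto, 1982), 20--72,
Lecture Notes in Math. 1016, Springer, Berlin, 1983.

Illusie, Luc: A new approach to de Rham-Witt complexes, after
Bhatt-Lurie-Mathew. Rend. Semin. Mat. Univ. Padova 146 (2021).

Illusie, Luc; Raynaud, Michel: Les suites spectrales associ\'ees au complexe de
de Rham-Witt. Publ. Math. IH\'ES 57, 73--212 (1983).

Jannsen, Uwe; Saito, Shuji; Zhao, Yigeng: Duality for relative logarithmic de
Rham-Witt sheaves and wildly ramified class field theory over finite fields.
Compos. Math. 154, 1306--1331 (2018).

de Jong, A. Johan: Smoothness, semi-stability and alterations. Publ. Math.
IH\'ES 83, 51--93 (1996).

Land, Markus; Tamme, Georg: On the $K$-theory of pullbacks. Ann. of Math. 190,
877--930 (2019).

Langer, Andreas; Zink, Thomas: De Rham-Witt cohomology for a proper and smooth
morphism. J. Inst. Math. Jussieu 3, 231--314 (2004).

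Mathew, Akhil: On $K(1)$-local $\TR$. Compos. Math. 157, 1079--1119 (2021).

Milne, James S.: Values of zeta functions of varieties over finite fields.
Amer. J. Math. 108, 297--360 (1986).

Milne, James S.; Ramachandran, Niranjan: The de Rham-Witt and
$\Z_p$-cohomologies of an algebraic variety. Adv. Math. 198, 36--42 (2005).

Milne, James S.; Ramachandran, Niranjan: The $p$-cohomology of algebraic
varieties and special values of zeta functions. J. Inst. Math. Jussieu 14,
801--835 (2015).

Morrow, Matthew: $K$-theory and logarithmic Hodge-Witt sheaves of formal
schemes in characteristic $p$. Ann. Sci. \'Ec. Norm. Sup. 52, 1537--1601
(2019).

Raynaud, Michel; Gruson, Laurent: Crit\`eres de platitude et de projectivit\'e.
Invent. Math. 13, 1--89 (1971).

The Stacks Project, stacks.math.columbia.edu.

Zhang, Yuanning: The stacky approach to de Rham-Witt cohomology.
arXiv:2610.28149 (2026).

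\end{document}
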